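\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NS}{{\rm NS}}

\title{Compact K\"ahler manifolds not dominated by\\ deformations of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We construct a simply connected compact K\"ahler sixfold $X$ such that no compact K\"ahler manifold, of any dimension, with a dominant meromorphic map to $X$ can be deformed or specialized to a projective variety. This remains true if dominations and K\"ahler deformations are alternated any number of times.
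\end{abstract}

\section{Introduction}
The Kodaira problem asks whether a compact K\"ahler manifold has an algebraic approximation, that is, arbitrarily small deformations which are projective. The answer is yes for surfaces \cite{kodaira} and threefolds \cite{lin}. Voisin \cite{voisin} gave counterexamples in all dimensions $\geq 4$, and further ones were found by Oguiso \cite{oguiso}. These are blow-ups of manifolds which do have algebraic approximations. In \cite{voisinjdg}, Voisin went on to construct uniruled manifolds none of whose smooth bimeromorphic models is homeomorphic to a projective manifold (see also \cite{GS}). In the opposite direction, Hacon and Wang \cite{HW} recently proved that minimal K\"ahler varieties have algebraic approximations.

One may try to rescue Kodaira's statement by allowing more than a bimeromorphic modification. Huybrechts \cite{huybrechts} asks what happens if modifications and deformations are alternated, or if ramified covers are allowed. Here we allow arbitrary dominant maps: {\it is every compact K\"ahler manifold dominated by one which deforms to a projective manifold?} This is the K\"ahler counterpart of the question whether every variety in characteristic $p$ is dominated by one which lifts to characteristic $0$, answered negatively in \cite{dobben}. The results above do not decide it, since they give no control on a dominating manifold of larger dimension.

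\begin{Defi} Let $X$, $Y$ be connected compact K\"ahler manifolds.

(1) $Y$ dominates $X$ if there is a dominant meromorphic map $Y\dashrightarrow X$.

(2) $Y$ is a K\"ahler deformation of $X$ if both are fibers of a smooth proper holomorphic map with connected base, all of whose fibers are K\"ahler.

(3) (Voisin \cite{voisinspec}.) $Y$ has a projective specialization if it is a fiber of a flat proper holomorphic map which has irreducible base and a projective, possibly singular, fiber.
\end{Defi}

Our main result answers the question negatively.

\begin{theo}\label{theomain} For every $n\geq 6$, there is a simply connected compact K\"ahler manifold $X$ of dimension $n$ such that no compact K\"ahler manifold dominating $X$ has a projective specialization. In particular, none has an algebraic approximation.
\end{theo}

The manifold $X$ is constructed in Section \ref{secex}. In Section \ref{secvariant} we prove that it does not help to iterate the two operations.

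\begin{theo}\label{theochain} For the same $X$, let $X=Y_0,Y_1,\ldots,Y_k$ be compact K\"ahler manifolds such that each $Y_{i+1}$ either dominates $Y_i$ or is a K\"ahler deformation of $Y_i$. Then $Y_k$ has no projective specialization. In particular, it is not projective.
\end{theo}

\begin{rema}{\rm One step, Proposition \ref{prosplit}, uses the existence of good minimal models for K\"ahler manifolds. This is a result of 2026, which we quote from the preprint \cite{HW} (see Theorem \ref{theommp}). It is not needed for Theorem \ref{theomain} when the dominating manifold has rationally connected fibers over $X$, for instance when it is bimeromorphic to $X\times\PP^r$.}
\end{rema}

Let us describe the strategy. In dimension $6$, $X$ is the fibered product of a $\PP^1$-bundle and of its pull-back under an automorphism of the base. This pattern comes from \cite{voisinjdg}, \cite{voisinspec}, where the bundles are built from a Poincar\'e line bundle. Our base $Z=S\times S'$ is instead a product of two K3 surfaces without curves. The bundle is due to Mukai and Buskin. The automorphism is one of those found by McMullen, which were first applied to the Kodaira problem in \cite{oguiso}.

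The second Chern class of a coherent sheaf $\FF$ on $Z$ determines an element $\alpha(\FF)$ of the field $K$ of Hodge endomorphisms of $H^2(S,\Q)$. We show that these elements all lie in a fixed Lorentz cone. Call an element of $K$ {\it positive} if it lies in the interior of this cone. If $\alpha(\FF)$ is positive, the same then holds for every sheaf containing $\FF$, which is what lets us pass to dominating manifolds. On the other hand, a positive element does not remain a Hodge class under any nontrivial small deformation of $Z$. To a compact K\"ahler manifold $Y$ with a surjective holomorphic map $f:Y\to Z$ we attach, by means of direct images of line bundles, a $\Q$-subspace $A(Y,f)\subset K$ (Definition \ref{defA}).

\begin{Defi} A compact K\"ahler manifold $Y$ is of positive type if there is a surjective holomorphic map $f:Y\to Z$ such that $A(Y,f)$ contains a positive element.
\end{Defi}

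\begin{theo}\label{theocrit} Let $Y$ be of positive type. Then

(i) every compact K\"ahler manifold dominating $Y$ is of positive type;

(ii) $Y$ has no projective specialization;

(iii) every K\"ahler deformation of $Y$ is of positive type.
\end{theo}

The sixfold $X$ is of positive type by Proposition \ref{proX}. Parts (i) and (ii), which give Theorem \ref{theomain}, are proved in Section \ref{secproof}. Part (iii), which then gives Theorem \ref{theochain}, is proved in Section \ref{secvariant}. Section \ref{secrem} contains some questions. All manifolds are connected, and ``Zariski open'' means the complement of a closed analytic subset.

\section{The example}\label{secex}
\subsection{The base $Z$}
By \cite{mcmullen}, \cite{GM}, there is a K3 surface $S$ with an automorphism $g$ such that the characteristic polynomial $P$ of $\gamma:=g^*$ on $H:=H^2(S,\Q)$ is a Salem polynomial of degree $22$ with $|P(1)|=1$. Thus $P$ is irreducible, it has two real roots $\lambda>1$ and $\lambda^{-1}$, and its other roots lie on the unit circle. The space $H$ has dimension $1$ over the field $K:=\Q[\gamma]$. We write $\langle\,,\rangle$ for the intersection form and $\sigma$ for a generator of $H^{2,0}(S)$.

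\begin{lemm}\label{leH} One has $\NS(S)=0$. The Hodge structure $H$ is irreducible, its endomorphism algebra is $K$, and it is not polarizable.
\end{lemm}
\begin{proof} The space $\NS(S)_\Q$ is a proper $K$-subspace of $H$, so it is zero. Given a Hodge substructure of $H$, either it or its orthogonal consists of $(1,1)$-classes. Hence $H$ is irreducible, and the action on $\sigma$ embeds its endomorphism algebra in $\C$. This algebra is then a field containing $K$ and acting on $H$, so it equals $K$. A polarization would induce a positive involution on $K$, making $K$ totally real or CM. But $K$ has both real and nonreal embeddings.
\end{proof}

For a $\PP^1$-bundle $q$, we call $q_*T_q$ its adjoint bundle. It has rank $3$.

\begin{theo}[Mukai \cite{mukai}, Buskin \cite{buskin}]\label{theoMB} Let $S$ be a K3 surface with $\NS(S)=0$. There are a K3 surface $S'$, a Hodge isometry $\psi:H^2(S,\Q)\to H^2(S',\Q)$, and a holomorphic $\PP^1$-bundle $P_1\to S\times S'$ with adjoint bundle $\mathcal{A}_1$, such that

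(a) $H^2(S,\Z)\cap\psi^{-1}H^2(S',\Z)$ has index $2$ in $H^2(S,\Z)$;

(b) the component of $c_2(\mathcal{A}_1)$ in $H^2(S,\Q)\otimes H^2(S',\Q)$ is a nonzero multiple of $\psi$.
\end{theo}

This is the rank $2$ case of the construction of \cite{buskin}, which we recall. Take a K3 surface $S_0$ whose Picard group is generated by a polarization $h$ of degree $12$. Let $S'_0$ be the moduli space of stable bundles with Mukai vector $(2,h,3)$. By Mukai's work, the universal bundle is stable, and its projectivization satisfies (b) for a Hodge isometry $\psi$. An integral class $x$ has integral image under $\psi$ exactly when $\langle x,h\rangle$ is even, which gives (a). By Verbitsky's theorem \cite{verbitsky}, the $\PP^1$-bundle deforms along chains of generic twistor lines, the lines of the two factors being matched by $\psi$. Such a chain joins $S_0$ to $S$, and (a), (b) are topological conditions.

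We fix these data for our surface $S$, and put $Z:=S\times S'$ and $\sigma':=\psi(\sigma)$. We have $\NS(S')=0$ as well. The K\"ahler cones of $S$ and $S'$ are therefore components of the cones of $(1,1)$-classes of positive square. Changing the sign of $\psi$ if necessary, we assume that it identifies the K\"ahler cones.

\begin{lemm}\label{leZ} Let $\Sigma$ be one of $S$, $S'$, $Z$.

(i) A generically finite dominant meromorphic map from an irreducible compact analytic space to $\Sigma$ is bimeromorphic. A meromorphic map from a compact manifold to $\Sigma$ is holomorphic, and has connected fibers if it is surjective.

(ii) $S$ and $S'$ are not bimeromorphic. The proper irreducible analytic subsets of $Z$ are the points and the fibers of the two projections.

(iii) On a dense Zariski open set of $Z$, every meromorphic function is constant and every meromorphic $1$-form is zero.
\end{lemm}
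\begin{proof} (i) The manifold $\Sigma$ is simply connected and contains neither curves nor divisors. By purity of the branch locus, it has no nontrivial irreducible normal finite cover. Stein factorization gives the first and the last assertions. A meromorphic map from a compact manifold is resolved by blow-ups with smooth centers. The fibers of the resolution are connected by chains of curves, so they are mapped to points of $\Sigma$.

(ii) Bimeromorphic K3 surfaces are isomorphic. If $u:S\to S'$ were an isomorphism, $u^*\psi$ would belong to $K$ and commute with $\gamma$. The index $2$ sublattice in (a) would then be $\gamma$-stable, and would contain the image of $\gamma-1$. This contradicts $|P(1)|=1$. If a proper irreducible analytic subset of $Z$ dominates one factor, it is generically finite over it, hence bimeromorphic to it. It thus cannot dominate both factors, and its image in one of them is a point.

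(iii) The complement of the open set has codimension $\geq 2$. By Levi's theorem the function or the form extends meromorphically to $Z$. It has no poles, as $Z$ has no divisors, and $H^0(Z,\Omega^1_Z)=0$.
\end{proof}

\subsection{Coherent sheaves on $Z$}
Let $e_+$, $e_-$ be real eigenvectors of $\gamma$ for $\lambda$, $\lambda^{-1}$. They are isotropic. They are orthogonal to $\sigma$, whose eigenvalue has modulus $1$, so they have type $(1,1)$. We normalize them so that $e_++e_-$ is a K\"ahler class of square $1$. For $a\in K$, let $a_+$, $a_-$, $a_0$ be the eigenvalues of $a$ on $e_+$, $e_-$, $\sigma$. They define an embedding $K\subset\R^2\times\C$. We write $a\geq 0$ if $a$ lies in the convex cone
$$a_+\geq 0,\qquad a_-\geq 0,\qquad a_+a_-\geq |a_0|^2,$$
and $a\geq b$ if $a-b\geq0$. We say that $a$ is {\it positive} if it lies in the interior of the cone. If $a\geq b$ and $b$ is positive, then so is $a$. As the nonzero proper faces of the cone are rays, we also have:
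\begin{equation}\label{eqcone}
\mbox{if $a_1,\ldots,a_r\geq0$ and their span contains a positive element, then $\textstyle\sum_i a_i$ is positive.}
\end{equation}

For $c\in H^4(Z,\Q)$, define $\alpha(c)\in{\rm End}(H)$ by
$$\langle\alpha(c)x,y\rangle=\int_Z c\cup {\rm pr}_1^*x\cup{\rm pr}_2^*\psi(y).$$
In other words, $c$ acts as a correspondence $H^2(S,\Q)\to H^2(S',\Q)$ by $\psi\circ\alpha(c)$. If $c$ is a Hodge class, then $\alpha(c)\in K$. If $U\subset Z$ is a dense Zariski open set, the kernel of $H^4(Z,\Q)\to H^4(U,\Q)$ is generated by classes of surfaces, and $\alpha$ vanishes on these by Lemma \ref{leZ}(ii). Hence $\alpha(c)$ depends only on $c_{|U}$.

Let $\FF$ be a coherent sheaf on $Z$. Choose a modification $\mu:\widetilde Z\to Z$, with $\widetilde Z$ a K\"ahler manifold, such that $\widetilde\FF:=\mu^*\FF/{\rm torsion}$ is locally free. We set
$$\alpha(\FF):=-\alpha(\mu_*{\rm ch}_2(\widetilde\FF))\in K.$$
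This element depends only on ${\rm ch}_2(\FF_{|U})$, for any dense Zariski open set $U$ on which $\FF$ is locally free. Moreover $\mu_*c_1(\widetilde\FF)\in\NS(Z)=0$. It follows that $\alpha$ is additive in exact sequences, vanishes on torsion sheaves, and satisfies
\begin{equation}\label{eqtensor}
\alpha(\FF^*)=\alpha(\FF),\qquad \alpha(\FF\otimes\mathcal{G})={\rm rk}(\mathcal{G})\,\alpha(\FF)+{\rm rk}(\FF)\,\alpha(\mathcal{G}).
\end{equation}

The next statement is the main point. The curvature inequality in its proof is the one underlying Verbitsky's theorem on hyperholomorphic bundles \cite{verbitsky}. We apply it to all the product hyperk\"ahler structures of $Z$ with factors of equal volume.

\begin{prop}\label{propos} For every coherent sheaf $\FF$ on $Z$, one has $\alpha(\FF)\geq0$. In particular, $\alpha(\FF)\geq\alpha(\FF')$ for every coherent subsheaf $\FF'\subset\FF$.
\end{prop}
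\begin{proof} By additivity and induction on the rank, we can assume that $\FF$ is reflexive and has no nonzero subsheaf of smaller rank. It is then stable of degree $0$ for every K\"ahler class. Its singular set has codimension $\geq3$, hence is finite. Let $U$ be the complement of this set.

Let $w,w'$ be K\"ahler classes on $S$, and let $r,r'$ be real classes in $\C\sigma\oplus\C\overline\sigma$, all four of square $1$. Let $\omega$, $\omega'$ be the Ricci-flat K\"ahler forms on $S$, $S'$ in the classes $w$, $\psi(w')$. Let $\rho$, $\rho'$ be the real parts of holomorphic $2$-forms which represent $r$, $\psi(r')$. Pointwise, $\rho^2=\omega^2$ and $\rho'^2=\omega'^2$. Thus $\rho+\rho'$ is the K\"ahler form of the product metric for a second complex structure on $Z$. Put
$$\Omega:=\omega\wedge\omega'-\rho\wedge\rho'.$$

We claim that $-\beta^2\wedge\Omega\geq0$ for every real $(1,1)$-form $\beta$ at a point of $Z$ which is primitive for $\omega+\omega'$. Write $\beta=\beta_1+\beta_2+\beta_{12}$, where $\beta_1$, $\beta_2$ come from the two factors and $\beta_{12}$ is the mixed part. Then
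$$\beta^2\wedge\Omega=(2\beta_1\wedge\beta_2+\beta_{12}^2)\wedge\Omega.$$
By primitivity, $\beta_1\wedge\omega=s\,\omega^2$ and $\beta_2\wedge\omega'=-s\,\omega'^2$ for some $s\in\R$, while $\beta_1\wedge\rho=0$ for reasons of type. So $-\beta_1\wedge\beta_2\wedge\Omega=s^2\omega^2\wedge\omega'^2\geq0$. The form $\beta_{12}$ is primitive for both complex structures. The pointwise Hodge--Riemann relations give
$$-\beta_{12}^2\wedge\omega\wedge\omega'=|\beta_{12}|^2\,{\rm vol},\qquad -\beta_{12}^2\wedge\rho\wedge\rho'=(|\beta'|^2-|\beta''|^2)\,{\rm vol},$$
where $\beta_{12}=\beta'+\beta''$ is the orthogonal decomposition into types $(1,1)$ and $(2,0)+(0,2)$ for the second complex structure. This proves the claim.

By Bando and Siu \cite{BS}, $\FF_{|U}$ has a Hermite--Einstein metric for $\omega+\omega'$ whose curvature $\Theta$ is square integrable. The Einstein constant is $0$. In a unitary frame, write $\frac{i}{2\pi}\Theta=\sum_j\beta^{(j)}t_j$, with $(t_j)$ an orthonormal basis of the Hermitian matrices. The $\beta^{(j)}$ are real primitive $(1,1)$-forms. The form $\xi:=-\frac12\sum_j(\beta^{(j)})^2$ is integrable, represents $-{\rm ch}_2(\FF_{|U})$, and satisfies $\xi\wedge\Omega\geq0$.

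Near each point of $Z\setminus U$, write $\Omega=d\eta$ with $\eta$ vanishing at that point. Let $\chi_\epsilon$ be a cut-off function equal to $1$ near the point and supported in the ball of radius $\epsilon$, with $|d\chi_\epsilon|=O(1/\epsilon)$. The forms $\Omega_\epsilon:=\Omega-\sum d(\chi_\epsilon\eta)$ are cohomologous to $\Omega$, have compact support in $U$, are uniformly bounded, and converge to $\Omega$ on $U$. By dominated convergence, $a:=\alpha(\FF)$ satisfies
$$\langle aw,w'\rangle-\langle ar,r'\rangle=\lim_{\epsilon\to0}\int_U\xi\wedge\Omega_\epsilon=\int_U\xi\wedge\Omega\geq0.$$
We can choose $r,r'$ so that $\langle ar,r'\rangle=|a_0|$. Taking $w=te_++t^{-1}e_-$ and $w'=e_++e_-$, we get $\frac12(ta_++t^{-1}a_-)\geq|a_0|$ for all $t>0$. This means that $a\geq0$.
\end{proof}

\subsection{The manifold $X$}
By a {\it rational fibration} we mean a compact K\"ahler manifold $V$ with a surjective holomorphic map $f:V\to Z$ whose general fiber $F$ is rationally connected, possibly a point. As $F$ has no holomorphic forms of positive degree, all holomorphic forms on $V$ come from $Z$. In particular $H^1(V,\OO_V)=0$. We state the next lemma over any base, since it will also be applied to deformations of $Z$.

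\begin{lemm}\label{lenorm} Let $f:V\to Z'$ be a surjective holomorphic map of compact K\"ahler manifolds, with connected general fiber $F$ of dimension $m$, such that $H^{2,0}(V)=f^*H^{2,0}(Z')$. Call a class $u\in H^2(V,\Q)$ normalized if $\int_Fu^m\neq0$ and $f_*(u^{m+1})=0$.

(i) A normalized class $u$ has type $(1,1)$. So do all the classes in the kernel $E_u$ of the map $H^2(V,\Q)\to H^2(Z',\Q)$, $x\mapsto f_*(xu^m)$. If $Z'=Z$, then $E_u=\NS(V)_\Q$.

(ii) There is a normalized class which is ample on $F$.
\end{lemm}
\begin{proof} For $v\in H^2(V,\C)$ and $y\in H^2(Z',\C)$, the projection formula gives
\begin{equation}\label{eqnorm} f_*((v+f^*y)^{m+1})=f_*(v^{m+1})+(m+1)\Big(\int_Fv^m\Big)y.\end{equation}
Any real class can be written $u=v+f^*y$, with $v$ of type $(1,1)$ and $y$ of type $(2,0)+(0,2)$. If $u$ is normalized, (\ref{eqnorm}) shows that $y=0$. The map in (i) is then a morphism of Hodge structures, and it is injective on $f^*H^2(Z')$. Its kernel thus has no $(2,0)$ part. If $Z'=Z$, the kernel contains $\NS(V)_\Q$ because $\NS(Z)=0$.

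For (ii), take $u$ rational and close to a K\"ahler class. Then $u_{|F}=v_{|F}$ is ample. By (\ref{eqnorm}), adding a suitable element of $f^*H^2(Z',\Q)$ makes $u$ normalized.
\end{proof}

For a rational fibration $V$ and $\ell\in\NS(V)_\Q$, let $c_V(\ell)\in H^4(Z,\Q)$ be the degree $4$ part of $-f_*(e^\ell\,{\rm td}(V))$. It is a Hodge class depending polynomially on $\ell$. We define
$$A(V):=\mbox{the $\Q$-span of the elements }\alpha(c_V(\ell))\in K,\quad \ell\in\NS(V)_\Q.$$
Suppose that a line bundle $L$ on $V$ has no higher cohomology on $F$. Apply the Riemann--Roch theorem for proper submersions over a Zariski open set of $Z$. Since $c_1(Z)=0$ and $\alpha(c_2(Z))=0$, we get
\begin{equation}\label{eqRR} \alpha(f_*L)=\alpha(c_V(c_1(L)))\in A(V).\end{equation}

\begin{lemm}\label{leA} Let $V$ be a rational fibration.

(i) If $A(V)$ contains a positive element, there are line bundles $M_1,\ldots,M_r$ on $V$ such that $\sum_j\alpha(f_*M_j)$ is positive.

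(ii) For every line bundle $M$ on $V$, there is $a\in A(V)$ with $a\geq\alpha(f_*M)$.
\end{lemm}
\begin{proof} By Lemma \ref{lenorm}, there is a line bundle $L$ on $V$ which is ample on $F$. For any $M$, formula (\ref{eqRR}) applies to $M\otimes L^k$ for $k\gg0$. As $c_V$ is polynomial, $A(V)$ is spanned by finitely many elements of the form $\alpha(f_*M_j)$. So (i) follows from Proposition \ref{propos} and (\ref{eqcone}).

For $k\gg0$, the sheaf $f_*L^k$ is nonzero, and multiplication of sections gives an injection
$$f_*M\hookrightarrow \mathcal{G}:=\mathcal{H}om\big(f_*L^k,f_*(M\otimes L^k)\big).$$
By (\ref{eqtensor}) and (\ref{eqRR}), $\alpha(\mathcal{G})\in A(V)$. By Proposition \ref{propos}, $\alpha(\mathcal{G})\geq\alpha(f_*M)$.
\end{proof}

Let $P_2:=(g^{-1}\times{\rm Id}_{S'})^*P_1$, with adjoint bundle $\mathcal{A}_2$. Our sixfold is
$$X:=P_1\times_ZP_2.$$
Being a $\PP^1\times\PP^1$-bundle over $Z$, it is K\"ahler and simply connected, and it is a rational fibration.

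\begin{prop}\label{proX} The space $A(X)$ contains the positive element $1+\gamma$.
\end{prop}
\begin{proof} By Theorem \ref{theoMB}, $\alpha(\mathcal{A}_1)$ is a nonzero rational number $\kappa$. Hence $\alpha(\mathcal{A}_2)=\kappa\gamma$. Let $L$ be the tensor product of the pull-backs of $T_{P_1/Z}$ and $T_{P_2/Z}$. It has no higher cohomology on the fibers, and its direct image is $\mathcal{A}_1\otimes\mathcal{A}_2$. By (\ref{eqtensor}) and (\ref{eqRR}), $3\kappa(1+\gamma)\in A(X)$. Finally,
$(1+\lambda)(1+\lambda^{-1})>4\geq|1+\gamma_0|^2$.
\end{proof}

\section{Proof of Theorem \ref{theomain}}\label{secproof}
\subsection{Preliminary results}
We first show that any compact K\"ahler manifold mapping onto $Z$ is swept out by rational fibrations with trivial normal bundle.

\begin{lemm}\label{leconst} Let $N$, $N'$ be complex manifolds with $N$ compact. Let $h:Z\times N'\dashrightarrow N$ be a meromorphic map whose partial differential along $N'$ is generically surjective. Then $h$ factors through $N'$.
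\end{lemm}
\begin{proof} For general $n'$, the map $h$ is holomorphic near $U\times\{n'\}$, with $U\subset Z$ dense and Zariski open. Let $\nu:=h(\cdot,n'):U\to N$. Suitable tangent vectors to $N'$ at $n'$ give sections of $\nu^*T_N$ which generically form a basis. The components of $d\nu$ in this basis are meromorphic $1$-forms on $U$. They vanish by Lemma \ref{leZ}(iii).
\end{proof}

We will use the following structure theorems.

\begin{theo}\label{theommp} (i) (Ou \cite{ou}.) A compact K\"ahler manifold which is not uniruled has pseudo-effective canonical bundle.

(ii) (Good minimal models; see \cite[Introduction and proof of Lemma 1.5]{HW} for the statement and the original references.) A compact K\"ahler manifold with pseudo-effective canonical bundle is bimeromorphic to a compact K\"ahler variety with canonical singularities and semiample canonical divisor.

(iii) (Bakker, Guenancia and Lehn \cite{BGL}.) A compact K\"ahler variety with canonical singularities and torsion canonical divisor has a finite quasi-\'etale cover which is a product of a torus and of other factors, on each of which the algebra of reflexive forms is generated by a volume form of degree $\geq2$ or by a symplectic form.
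\end{theo}

Recall that a compact K\"ahler manifold $Y$ has a rational quotient $Y\dashrightarrow Q$. This is an almost holomorphic map with rationally connected general fibers, whose very general fiber contains all the rational curves meeting it. We can take for $Q$ a compact K\"ahler manifold, and $Q$ is not uniruled \cite{campana}, \cite{GHS}. Any map $f:Y\to Z$ factors through $Q$.

\begin{prop}\label{prosplit} If $f:Y\to Z$ is surjective, then $Q$ is bimeromorphic over $Z$ to $Z\times N$, for a compact K\"ahler manifold $N$ which is not uniruled.
\end{prop}
\begin{proof} {\it Step 1: the general point of $Q$ lies on a subvariety mapping bimeromorphically to $Z$.} Let $Q'$ be a good minimal model of $Q$. Let $Q'\to B$ be the fibration defined by its canonical divisor, with $B$ projective, and let $G$ be a general fiber. The image of $Q'$ in $B\times Z$ defines a meromorphic map from $Z$ to a Chow variety of $B$, which is constant by Lemma \ref{leZ}(iii). This image dominates $B$, so it is $B\times Z$. Hence $G$ dominates $Z$.

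Let $\prod_iG_i\to G$ be a cover as in Theorem \ref{theommp}(iii). At most one factor has nonzero $1$-forms, so the pull-back of $\sigma$ is a sum of $2$-forms coming from the factors. Its square is zero, so exactly one summand is nonzero, say the one on $G_1$. The map to $S$ then factors through $G_1$. If $G_1$ were a torus, the general fibers of $G_1\to S$ would be compact leaves of a linear foliation. Then $S$ would be dominated by a $2$-dimensional torus, hence bimeromorphic to it by Lemma \ref{leZ}(i), which is absurd. So the $2$-form on $G_1$ is a volume form or a symplectic form, and its square is zero. Thus $G_1$ is a surface, bimeromorphic to $S$. In the same way, the map to $S'$ factors through a factor bimeromorphic to $S'$. By Lemma \ref{leZ}(ii) this is another factor, say $G_2$. The images of the subvarieties $G_1\times G_2\times\{{\rm pt}\}$ have the required property.

{\it Step 2.} The cycle space of $Q$ has countably many irreducible components, which are compact and bimeromorphic to K\"ahler manifolds \cite{fujiki}. By Step 1, one of them parameterizes a covering family whose general member is irreducible of degree $1$ over $Z$. Let $N$ be a smooth K\"ahler model of this component. We get a dominant meromorphic map over $Z$
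$$e:Z\times N\dashrightarrow Q$$
such that $n\mapsto e(\cdot,n)$ is generically injective. It suffices to show that $e$ is bimeromorphic, since $N$ is then not uniruled.

For general $n$, the kernel of the differential of $e(z,\cdot)$ at $n$ is a subspace of $T_{N,n}$ depending meromorphically on $z$. By Lemma \ref{leZ}(iii) it does not depend on $z$. These kernels define a foliation on an open set of $N$, along whose leaves $e(\cdot,n)$ is constant. The leaves are thus points, and $e$ is generically finite.

Let $R$ be a desingularized irreducible component, dominating $Q$, of the closure of
$$\{(z,n,n_1):\ e(z,n)=e(z,n_1)\}.$$
Both projections $R\to Z\times N$ are surjective and generically finite. Let $R\to N'\to N$ be the Stein factorization of the coordinate $n$. The general fiber of $R\to N'$ is generically finite over $Z$, so $R$ is bimeromorphic to $Z\times N'$ by Lemma \ref{leZ}(i). By Lemma \ref{leconst}, the coordinate $n_1$ factors through $N'$. Therefore $e(\cdot,n)=e(\cdot,n_1)$ at the general point of $R$, so $n=n_1$. Hence $e$ has degree $1$.
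\end{proof}

By Lemma \ref{leconst}, the resulting fibration $Y\dashrightarrow N$ is unique up to a bimeromorphic change of $N$. It is almost holomorphic, because the image in $N$ of the total transform of its indeterminacy locus is covered by rational curves. We call its general fibers the {\it slices} of $(Y,f)$. They form a smooth family of compact submanifolds of $Y$ with trivial normal bundle, over a Zariski open set of $N$, and $f$ makes them rational fibrations.

We now turn to deformations. We write $f=(p,p')$, with $p:Y\to S$ and $p':Y\to S'$. Small deformations are taken over a ball, which we shrink when needed.

\begin{lemm}\label{lestab} Let $Y$ be a compact K\"ahler manifold and let $f:Y\to Z$ be surjective. For every small deformation $(Y_t)$ of $Y$, there are deformations $(S_t)$, $(S'_t)$ of $S$, $S'$ and a holomorphic family of maps $f_t:Y_t\to S_t\times S'_t$ extending $f$.
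\end{lemm}
\begin{proof} We treat $p$; the case of $p'$ is identical. By Horikawa \cite[Theorem 8.1]{horikawa}, it suffices that $H^i(S,T_S)\to H^i(Y,p^*T_S)$ be surjective for $i=1$ and injective for $i=2$. We have $H^2(S,T_S)=0$ and $p_*\OO_Y=\OO_S$. By the Leray spectral sequence, it is enough to prove
\begin{equation}\label{eqvan} H^0(S,T_S\otimes R^1p_*\OO_Y)=0.\end{equation}

Let $d=\dim Y-2$. The sheaves $R^jp_*K_Y$ are torsion free \cite{takegoshi}. They thus vanish for $j>d$, and the trace map $R^dp_*K_Y\to K_S$ is injective. The trace is also surjective, as it sends $p^*\sigma\wedge\omega^d$, for $\omega$ a K\"ahler form, to a nonzero multiple of $\sigma$. Relative duality \cite{RRV} gives a spectral sequence
$$\mathcal{E}xt^i(R^{d-j}p_*K_Y,K_S)\Rightarrow R^{i+j}p_*\OO_Y.$$
Hence $R^1p_*\OO_Y\cong\mathcal{H}om(R^{d-1}p_*K_Y,K_S)$ is torsion free.

The map $p$ is smooth over the complement $S^0$ of a finite set, and $S^0$ is simply connected. The Hodge filtration on $R^1p_*\C$ defines a holomorphic map from $S^0$ to a Grassmannian. It is constant, since meromorphic functions on $S^0$ are constant. So $R^1p_*\OO_Y$ is a trivial bundle on $S^0$. As $H^0(S^0,T_S)=H^0(S,T_S)=0$, we get (\ref{eqvan}).
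\end{proof}

\begin{prop}\label{prodef} Let $f:V\to Z$ be a rational fibration, and let $f_t:V_t\to S_t\times S'_t$ be a small deformation of it.

(i) If the families $(S_t)$, $(S'_t)$ are trivial, then $V_t$ is a rational fibration and $A(V_t)=A(V)$.

(ii) If $A(V)$ contains a positive element, then the families $(S_t)$, $(S'_t)$ are trivial.
\end{prop}
\begin{proof} The manifold $V_t$ is K\"ahler, and the general fiber of $f_t$ is rationally connected. As $h^{2,0}(V_t)=2$, Lemma \ref{lenorm} applies to $f_t$. Being normalized is a topological condition on $u$, and the space $E_u$ is also defined topologically. Hence the classes of $\NS(V)_\Q$ remain of type $(1,1)$ on $V_t$, and in case (i) we have $\NS(V_t)_\Q=\NS(V)_\Q$. Since the Todd class and the Gysin map do not depend on $t$, this proves (i). It also shows in all cases that the classes $c_V(\ell)$, $\ell\in\NS(V)_\Q$, are Hodge classes on $S_t\times S'_t$.

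Let now $a\in A(V)$ be positive. We just saw that $\psi\circ a:H^2(S_t,\Q)\to H^2(S'_t,\Q)$ is a morphism of Hodge structures. Composing with its adjoint, we find that $b:=a^\dagger a$ is an endomorphism of the Hodge structure $H^2(S_t,\Q)$. Here $\dagger$ is adjunction for $\langle\,,\rangle$, which acts on $K$ by $\gamma\mapsto\gamma^{-1}$. Thus $b$ belongs to $K_0:=\Q[\gamma+\gamma^{-1}]$, and
$$b_+=a_+a_->|a_0|^2=b_0.$$
So $b\notin\Q$. As $[K_0:\Q]=11$ is prime, $b$ generates $K_0$, and its eigenspaces in $H_\C$ have dimension $2$. The one containing $\sigma$ is $\C\sigma\oplus\C\overline\sigma$. The line $H^{2,0}(S_t)$ is an isotropic eigenline of $b$ depending continuously on $t$, so it equals $\C\sigma$. Then $H^{2,0}(S'_t)=\C\,\psi(a\sigma)=\C\sigma'$. We conclude by the local Torelli theorem.
\end{proof}

By Proposition \ref{prodef}(i), all the slices $V$ of $(Y,f)$ have the same space $A(V)$.

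\begin{Defi}\label{defA} We set $A(Y,f):=A(V)$, where $V$ is a slice of $(Y,f)$.
\end{Defi}

A rational fibration is its own unique slice. Proposition \ref{proX} thus says that $X$ is of positive type.

We will use Kodaira's theorem \cite{kodcomp} in the following form.

\medskip
$(*)$ {\it Let $\mathcal{Y}\to B$ be a small deformation of $Y$, and let $V\subset Y$ be a compact submanifold with trivial normal bundle and $H^1(V,\OO_V)=0$. Then a neighborhood of $V$ in $\mathcal{Y}$ is smoothly fibered by deformations of $V$, each contained in a fiber $Y_t$.}
\medskip

Indeed, the normal bundle of $V$ in $\mathcal{Y}$ is an extension of trivial bundles, hence is trivial, and its $H^1$ vanishes.

\begin{coro}\label{cororigid} If $A(Y,f)$ contains a positive element, then $f$ extends to a holomorphic family of maps $f_t:Y_t\to Z$ along any small deformation $(Y_t)$ of $Y$.
\end{coro}
\begin{proof} Lemma \ref{lestab} gives maps $f_t:Y_t\to S_t\times S'_t$. By $(*)$, a slice $V$ extends to a smooth family of submanifolds $V_t\subset Y_t$. Apply Proposition \ref{prodef}(ii) to the restrictions of the $f_t$ to the $V_t$.
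\end{proof}

\subsection{Dominant maps}
\begin{proof}[Proof of Theorem \ref{theocrit}(i)] Suppose that $A(Y,f)$ contains a positive element, and let $\pi:Y'\dashrightarrow Y$ be dominant. The map $f':=f\circ\pi$ is holomorphic by Lemma \ref{leZ}(i), and it is surjective. The map $\pi$ induces a dominant map $Z\times N'\dashrightarrow Z\times N$ over $Z$ between the rational quotients. By Lemma \ref{leconst}, this map is the product of ${\rm Id}_Z$ and a dominant map $N'\dashrightarrow N$. For a general slice $V$ of $Y$, we thus have slices $V'_c$ of $Y'$ and meromorphic maps $\pi_c:V'_c\dashrightarrow V$ over $Z$ whose images have dense union in $V$. The individual maps $\pi_c$ need not be dominant.

Let $M$ be a line bundle on $V$. Its pull-back by $\pi_c$ is defined outside codimension $2$, and extends to a line bundle $M_c$ on $V'_c$. (Pull back to a resolution of $\pi_c$, push forward and take the double dual.) Pulling back sections gives morphisms of torsion free sheaves
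$$f_*M\longrightarrow f'_*M_c.$$
Their kernels are saturated subsheaves of $f_*M$, and by density they have zero intersection. For reasons of rank, finitely many of them already have zero intersection. Hence $f_*M$ injects in a finite sum $\bigoplus_cf'_*M_c$. By Proposition \ref{propos} and Lemma \ref{leA}(ii), there are elements $a_c\in A(V'_c)=A(Y',f')$ with
$$\sum_ca_c\geq\sum_c\alpha(f'_*M_c)\geq\alpha(f_*M).$$
We apply this to the line bundles $M_1,\ldots,M_r$ of Lemma \ref{leA}(i) and add up. We obtain $a\in A(Y',f')$ with $a\geq\sum_j\alpha(f_*M_j)$. So $a$ is positive.
\end{proof}

\subsection{Projective specializations}
To deal with singular projective fibers, we follow Voisin \cite{voisinspec} in using limit Hodge structures. As she points out, only the central fiber has to be projective.

\begin{theo}[Steenbrink \cite{steenbrink}; see also \cite{GN} and {\cite[Sections 2.2 and 3.2]{voisinspec}}]\label{theost} Let $\mathcal{Y}\to D$ be a proper holomorphic map from a manifold to a disc, smooth over $D^*$, whose central fiber is a projective reduced divisor with simple normal crossings.

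(i) The monodromy $T$ on $H^2(Y_t,\Q)$ is unipotent.

(ii) The limit cohomology $H^2_{\rm lim}$ has a mixed Hodge structure $(W,F)$ with polarizable graded pieces, and ${\rm Ker}\,(T-1)\subset W_2$.

(iii) Near $0$, the Hodge filtration of the smooth fibers extends to a filtration of Deligne's canonical extension by subbundles, which induces $F$ on its fiber $H^2_{\rm lim}\otimes\C$ at $0$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{theocrit}(ii)] Suppose that $A(Y,f)$ contains a positive element. Let $\pi:\mathcal{Y}\to B$ be flat and proper, with $B$ irreducible, $Y_b\cong Y$ and $Y_0$ projective. By desingularization, we can assume that $B$ is a connected manifold. Let $B^0\subset B$ be the set over which the fibers are smooth with Fr\"olicher spectral sequence degenerating at $E_1$. By semicontinuity it is Zariski open, hence connected, and it contains $b$. Over $B^0$, the Hodge filtration is given by holomorphic subbundles $F^i$ of $R^2\pi_*\C\otimes\OO_{B^0}$.

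Let $\mathcal{I}$ be the sheaf on $B^0$ of locally constant families of $\Q$-linear maps $\iota:H\to H^2(Y_t,\Q)$ such that $\iota(F^iH)\subset F^iH^2(Y_t,\C)$ for all $i$ and $t$. Here $H$ carries its fixed Hodge structure. These conditions are holomorphic in $t$, so $\mathcal{I}$ is a local system by analytic continuation. It is nonzero, since $p^*$ belongs to $\mathcal{I}_b$ by Corollary \ref{cororigid}. The elements of $\mathcal{I}_b$ are morphisms of Hodge structures and $H$ is irreducible. Hence every nonzero germ of $\mathcal{I}$, at any point, is injective.

Choose a disc $D\to B$ centered at $0$ and mapping $D^*$ to $B^0$. After a finite base change and semistable reduction, the induced family satisfies the assumptions of Theorem \ref{theost}; the new central fiber is projective because it is projective over $Y_0$. The monodromy of $\mathcal{I}$ on $D^*$ is unipotent, so it fixes some $\iota\neq0$. By (ii), $\iota(H)\subset W_2H^2_{\rm lim}$. For $x\in F^iH$, the single-valued flat section $\iota(x)$ extends to a section of the canonical extension, and it lies in $F^i$ over $D^*$. By (iii), $\iota(x)\in F^iH^2_{\rm lim}$. Thus $\iota$ is an injective morphism of mixed Hodge structures. By strictness, it embeds $H$ in the polarizable Hodge structure ${\rm Gr}^W_2H^2_{\rm lim}$. This contradicts Lemma \ref{leH}.
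\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}] In dimension $n$, we take $X\times\PP^{n-6}$, where $X$ is the sixfold of Section \ref{secex}. A compact K\"ahler manifold dominating it also dominates $X$. It is of positive type by Proposition \ref{proX} and Theorem \ref{theocrit}(i), so it has no projective specialization by Theorem \ref{theocrit}(ii).
\end{proof}

\section{Iterated variant and further remarks}
\subsection{Proof of Theorem \ref{theochain}}\label{secvariant}
Theorem \ref{theochain} follows by induction from Proposition \ref{proX} and Theorem \ref{theocrit}, of which only part (iii) remains to be proved. Any two points of a connected analytic space are joined by a chain of discs. We may therefore consider a smooth proper family $\mathcal{Y}\to D$ over a disc, all of whose fibers are K\"ahler.

Such a family carries a smooth family of K\"ahler forms, and the volume of a cycle in a fiber depends only on its homology class. By Bishop's theorem, the irreducible components of the relative cycle space are proper over $D$ (see \cite{fujiki}). The same holds for $\mathcal{Y}\times Z\to D$. We recall a standard consequence.

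\begin{lemm}\label{lemrc} The dimension $m(t)$ of the general fiber of the rational quotient of $Y_t$ does not depend on $t$.
\end{lemm}
\begin{proof} Apply $(*)$ to a general fiber of the rational quotient of $Y_{t_1}$. Its deformations are rationally connected and fill an open set of $\mathcal{Y}$. By properness, the cycles in the corresponding component of the relative cycle space cover $\mathcal{Y}$. Their supports are rationally chain connected, as this property is preserved by specialization. Hence $m(t)\geq m(t_1)$ for all $t$ and $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theocrit}(iii)] Suppose that $A(Y_0,f)$ contains a positive element. Let $s$, $s'$ be the flat families of classes on the $Y_t$ extending $p^*\sigma$, $p'^*\sigma'$.

{\it Step 1: for each $t\in D$, there is a unique surjective map $f_t=(p_t,p'_t):Y_t\to Z$ with $p_t^*\sigma=s$ and $p_t'^*\sigma'=s'$.} For $t$ near $0$, such maps are given by Corollary \ref{cororigid}. Their graphs lie in one irreducible component of the relative cycle space of $\mathcal{Y}\times Z$. This component is proper over $D$, hence maps onto $D$. A cycle in it lying over $t$ has degree $1$ over $Y_t$. It is thus the sum of the graph of a meromorphic map $f_t$, which is holomorphic by Lemma \ref{leZ}(i), and of components which do not dominate $Y_t$. As correspondences, the latter send the holomorphic forms of $Z$ to $0$. So $f_t$ pulls back $\sigma$, $\sigma'$ to $s$, $s'$. It is surjective because $s\cup s'\neq0$.

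The general fibers of $p_t$ are connected, so they are the leaves of the kernel of the holomorphic $2$-form $s$. Hence $p_t$ is unique up to an automorphism of $S$ fixing $\sigma$. Such an automorphism acts trivially on $H$ by Lemma \ref{leH}, so it is the identity by the Torelli theorem. The same applies to $p'_t$.

{\it Step 2: the space $A(Y_t,f_t)$ is locally constant.} Fix $t_1\in D$ and deform $f_{t_1}$ by Lemma \ref{lestab}. The classes $s$, $s'$ have type $(2,0)$ on all the fibers by Step 1. Hence the deformed K3 surfaces have constant periods, and form trivial families. By uniqueness, the deformed maps are the $f_t$, which thus depend holomorphically on $t$.

Let $V$ be a slice of $Y_{t_1}$, and fix $t$ near $t_1$. By $(*)$, there are deformations $V_c\subset Y_t$ of $V$, parameterized by a ball $N'$, which fill an open set of $Y_t$. By Proposition \ref{prodef}(i), they are rational fibrations with $A(V_c)=A(V)$. Their general fibers over $Z$ are rationally connected of dimension $m(t_1)$. By Lemma \ref{lemrc}, for general $c$ these are fibers of the rational quotient $Y_t\dashrightarrow Z\times N_t$. We get a generically submersive meromorphic map $Z\times N'\dashrightarrow Z\times N_t$ over $Z$. By Lemma \ref{leconst}, the general $V_c$ is mapped to a point of $N_t$. It has the dimension of a slice of $Y_t$, so it is a slice. Hence
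$$A(Y_t,f_t)=A(V_c)=A(V)=A(Y_{t_1},f_{t_1}).$$

It follows that $A(Y_t,f_t)=A(Y_0,f)$ for all $t\in D$, so every fiber is of positive type.
\end{proof}

\subsection{Further remarks}\label{secrem}
Unlike the theorems of \cite{voisin} and \cite{voisinjdg}, our results concern deformations and not homeomorphism types: the proof uses the holomorphic map to $Z$ and the slices, which we do not know how to recover from the topology.

\begin{question} Can a compact K\"ahler manifold dominating $X$ be homeomorphic to a projective manifold?
\end{question}

By \cite{kodaira} and \cite{lin}, there is no manifold as in Theorem \ref{theomain} in dimension $\leq3$.

\begin{question} Are there such manifolds in dimension $4$ or $5$?
\end{question}

Finally, the situation changes if dominant maps are replaced by embeddings. The bundle $P_1$ deforms along a twistor line of $Z$, and the projective members are dense in this line. So $P_1\cong P_2$ has an algebraic approximation, and so does the manifold $P_1\times P_2$, which contains $X$.

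\begin{question} Is every compact K\"ahler manifold a submanifold of a compact K\"ahler manifold having an algebraic approximation?
\end{question}

\end{document}
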